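\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{A Nearly-Linear-Time Algorithm for Exact Max Flow in All but the Sparsest Graphs, and its Minimum-Cost Generalization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm for the exact maximum flow and minimum-cost flow problems in directed graphs. On graphs with $n$ vertices, $m$ edges and polynomially bounded integer data, it runs in time
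\[
\Ot(m)+n\,2^{O(\sqrt{\log n\log\log n})}.
\]
The best earlier bounds were $m\,e^{O(\log^{3/4}m\,\log\log m)}$ and $\Ot(m+n^{1.5})$. We improve the first at every density, and we extend the range in which nearly linear time is known from $m\ge n^{1.5}$ to $m\ge n^{1+o(1)}$.

The algorithm rests on two tools:
\begin{itemize}
\item A recursion that replaces almost all edges by stars. The total size of its subproblems shrinks from level to level, so a solver with subpolynomial overhead can be used at the bottom without charging that overhead to the edges.
\item A descent method that moves along cuts and needs only \emph{static} congestion approximators. It never deletes an edge from a cut sparsifier.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph with capacities $u_e$. The \textbf{maximum $s$-$t$ flow problem} asks for the largest flow from $s$ to $t$ with $0\le f_e\le u_e$ on every edge. In the more general \textbf{minimum-cost flow problem}, we are also given costs $c_e$ and demands $b_v$, and we seek the cheapest flow that respects the capacities and has net inflow $b_v$ at each vertex $v$.

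Kelner, Lee, Orecchia and Sidford~\cite{KLOS} showed how to find a $(1-\varepsilon)$-approximate maximum flow in an undirected graph in time $m\,2^{O(\sqrt{\log n\log\log n})}\varepsilon^{-2}$. Later work removed either the subpolynomial factor or the dependence on $\varepsilon$. For general graphs with fewer than $n^{1.5}$ edges, no algorithm removed both.

In this paper we compute exact minimum-cost flows in directed graphs in time
\[
\Ot(m)+n\,2^{O(\sqrt{\log n\log\log n})}
\]
(Theorem~\ref{thm:main}). Compared with~\cite{KLOS}, the factor $\varepsilon^{-2}$ is gone, and the subpolynomial factor multiplies $n$ in place of $m$. The running time is therefore optimal up to logarithmic factors once the average degree exceeds $2^{C\sqrt{\log n\log\log n}}$ for a constant $C$. For sparser graphs, the exponent $\sqrt{\log n\log\log n}$ improves on the best earlier exponent, $\log^{3/4}n\log\log n$.

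The bound one would most like is $\Ot(m)$ for all graphs. We do not prove it: on graphs of bounded degree, a subpolynomial factor remains. We also do not improve the known bounds for multicommodity flow.

\subsection{Related Work}

We review the bounds that we improve and the ideas that we borrow.

\paragraph{\bf Approximate flows in undirected graphs}
Almost-linear time was reached independently in~\cite{KLOS} and by Sherman~\cite{She13}. Peng~\cite{Peng} combined Sherman's method with the congestion approximators of R\"acke, Shah and T\"aubig~\cite{RST} to obtain nearly linear time for constant $\varepsilon$. Sherman~\cite{She17} then obtained $\Ot(m/\varepsilon)$, and Sidford and Tian~\cite{ST} obtained $\Ot(m+\sqrt{mn}/\varepsilon)$. The logarithmic factors are still being reduced~\cite{LRW,FLL,Vaughn}. We use congestion approximators as a black box. Like Peng's, our recursion is efficient because its total size decreases.

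\paragraph{\bf Interior point methods for dense graphs}
Van den Brand, Lee, Liu, Saranurak, Sidford, Song and Wang~\cite{dense} solved minimum-cost flow in time $\Ot(m+n^{1.5})$. From their work we take the use of expander decompositions to find the edges across which potentials have moved. We also rely on a principle of robust interior point methods~\cite{CLS}: along a path followed in small steps, few coordinates change quickly.

\paragraph{\bf Almost-linear-time exact algorithms}
Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva~\cite{CKL} gave the first $m^{1+o(1)}$-time exact algorithm. The fastest that we know of takes time $m\,e^{O(\log^{3/4}m\log\log m)}$ and is due to van den Brand, Chen, Kyng, Liu, Meierhans, Probst Gutenberg and Sachdeva~\cite{dual}. Recent papers~\cite{LW,KMPS} simplify these algorithms without improving that bound.

The closest work to ours is~\cite{dual}. It moves dual potentials along the cuts of a tree sparsifier and updates edges lazily, and our inner solver does the same. Its tree is maintained under insertions and deletions by a dynamic expander hierarchy, which we avoid. Our rule for rebuilding trees is a variant of the rebuilding game of~\cite{CKL}.

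\paragraph{\bf Incremental cut sparsifiers}
Insertions are much easier than deletions. To absorb new edges into a tree sparsifier, it suffices to recompute the union of the root paths of their endpoints. This construction appears in the work of Chen, Goranci, Henzinger, Peng and Saranurak~\cite{CGHPS}. Our contribution is to show that it is enough for exact flow.

\subsection{Our Approach}

We minimize a smoothed dual objective $F$ over vertex potentials. Each edge has a \emph{scale}, which is the distance its potential difference can move before its contribution to $F$ changes character. A constant number of calls to a solver halves the smoothing parameter, and each call must lower $F$ by roughly $m$.

\subsubsection*{The outer recursion: stars and homotopy}
In a proximal step, we make each edge's function linear near the current point. We pay for the lost curvature with $\Ot(n)$ new edges, arranged in stars. An original edge can then be ignored until one of two star edges has moved far, and this costs a definite amount of objective value. So the effective size of the subproblem is about $n$ plus the decrease that it achieves.

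This alone gains nothing, because the decreases add up to $m$. We therefore release the gradient gradually, a $1/N$ fraction at a time. The decreases are then of second order and add up to about $m/N$. After $O(\sqrt{\log n/\log\log n})$ levels of recursion with $N=\log n$, the total size is small enough for the inner solver.

\subsubsection*{The inner solver: stale weights are harmless}
The inner solver needs a tree that approximates the cuts for edge weights inversely proportional to the scales. These weights rise and fall. We only add edges to the tree, so it may overestimate cuts badly and hide a good step.

The remedy comes from the linear growth of $F$. The weighted diameter of a sublevel set, measured with the weights at a point $x$, is bounded by the largest first-order gain available at $x$. If the tree offers no step, then the gain available now is much smaller than the gain at one of the points where the tree was patched. Patching again at the current point lowers that bound. Since the gain is polynomially bounded, a logarithmic number of consecutive failures suffices at each level.

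\section{Preliminaries}

\textbf{General Notation:} The notation $\Ot$ hides powers of $\log n$, and
\[
\chi=2^{\sqrt{\log n\log\log n}}.
\]
Thus $(\log n)^{O(\sqrt{\log n/\log\log n})}=\chi^{O(1)}$. We assume that $n$ is large and that $m\le n^{O(1)}$. Constants may depend on the exponents in the polynomial bounds on the input. ``With high probability'' means with probability $1-n^{-c}$ for any prescribed constant $c$. Running times count arithmetic operations.

\textbf{Graphs:} Parallel edges are allowed and loops are not. For a vector $x$ on the vertices and an edge $e$ from $v$ to $v'$, we write $x(e)=x_{v'}-x_v$. For weights $w\ge0$ we set $\norm{x}_w=\sum_e w_e|x(e)|$. The set of edges with exactly one endpoint in $C$ is $\partial C$. An unweighted graph is a \emph{$\phi$-expander} if $|\partial C|$ is at least $\phi$ times the sum of the degrees in $C$ whenever $C$ has at most half of the total degree.

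\textbf{Convex Functions:} For a differentiable convex $F$ with minimum $F^*$, let
\begin{equation}\label{eq:breg}
\gain_F(x,z)=\ip{\nabla F(x)}{x-z},\qquad D_F(z,x)=F(z)-F(x)+\gain_F(x,z)\ge0 .
\end{equation}
In particular, $F(x)-F^*\le\gain_F(x,x^*)$ for every minimizer $x^*$.

\textbf{The Penalty:} We use $\psi(t)=|t|-\ln(1+|t|)$, for which $\psi'(t)=t/(1+|t|)$ and $\psi''(t)=(1+|t|)^{-2}$. Its elementary properties are collected in Fact~\ref{fact:psi}.

\textbf{Trees:} Let $T$ be a rooted tree whose leaves include the vertices of a graph, and let each non-root node $a$ have a capacity $\capa(a)>0$. Write $C_a$ for the set of graph vertices in the subtree of $a$. For a vector $h$ on the graph vertices, define
\[
\norm{h}_T=\min\sum_a\capa(a)\,|h_a-h_{\mathrm{parent}(a)}|,
\]
where the minimum is over extensions of $h$ to all nodes. Since $h$ equals a constant plus $\sum_a(h_a-h_{\mathrm{parent}(a)})\one_{C_a}$, we have
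\begin{equation}\label{eq:tree}
g\perp\one\ \text{ and }\ |g(C_a)|\le\eta\,\capa(a)\ \text{ for all }a\quad\Longrightarrow\quad\ip{g}{h}\le\eta\norm{h}_T .
\end{equation}

We use two published algorithms.

\begin{theorem}[Congestion approximators~\cite{RST,Peng,LRW}]\label{thm:approx}
Given a connected undirected graph with $k$ edges and integer capacities $w_e\in[1,\bar w]$, one can compute in time $k\,\polylog(k\bar w)$ a laminar family of vertex sets of depth $\polylog(k\bar w)$. With probability at least $1/2$, every demand $b\perp\one$ that satisfies $|b(C)|\le w(\partial C)$ for all sets $C$ in the family can be routed with congestion $\polylog(k\bar w)$.
\end{theorem}

\begin{theorem}[Expander decomposition~\cite{SW}]\label{thm:exp}
There is $\phi=\Omega(\log^{-3}n)$ with the following property. Given an unweighted graph with $n$ vertices and $k$ edges, where $n\le k\le n^{O(1)}$, one can partition the vertices in time $\Ot(k)$ so that, with high probability, each part induces a $\phi$-expander and at most $k/2$ edges join different parts.
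\end{theorem}

\section{Solving Max-Flow Using a Smoothed Dual}

\subsection{Smoothed Objectives}

We first isolate the convex problem to which flow will be reduced.

\begin{definition}\label{def:obj}
A \emph{smoothed objective} on a connected graph is a function that equals, up to an additive constant,
\[
F(x)=\ip{q}{x}+\sum_{e\in E}\psi\Big(\frac{x(e)-c_e}{a_e}\Big),\qquad q\perp\one,\quad a_e>0 .
\]
The \emph{scale} of $e$ at $x$ is $\sigma_e(x)=a_e+|x(e)-c_e|$. We call $F$ \emph{$M$-bounded from $x^0$} if $1/M\le a_e\le M$, $|c_e|\le M$ and $F(x^0)-F^*\le M$, and if every $x$ with $F(x)\le F(x^0)$ satisfies $|x(e)|\le M$ for all $e$.
\end{definition}

The term of edge $e$ has second derivative $\sigma_e^{-2}$. Sections~\ref{sec:outer} and~\ref{sec:inner} prove the following theorem.

\begin{theorem}[Solver]\label{thm:solver}
Let $n\le M\le n^{O(1)}$. There is a number $\Gamma=m\log n+n\chi^{O(1)}$ for which the following holds. Let $F$ be $M$-bounded from $x^0$, and let $\gamma=F(x^0)-F^*$. With high probability, in time $\Ot(\gamma+\Gamma)$, we can find $x$ with $F(x)\le F(x^0)$ and
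\[
\gain_F(x,z)\le F(z)-F^*+\frac{\gamma+\Gamma}{4}\qquad\text{whenever }|z(e)|\le M\text{ for all }e .
\]
In particular, $F(x)-F^*\le(\gamma+\Gamma)/4$.
\end{theorem}

\subsection{Minimum-Cost Flow Formulation}

Consider an instance whose capacities, costs and demands are integers of absolute value at most $U=n^{O(1)}$. We discard edges of capacity zero and make two standard modifications.

First, add a new vertex and join it to every other vertex in both directions, by edges of capacity $4(m+1)U$ and cost $nU+1$. An optimal flow uses these edges only if the original instance is infeasible. The new graph is connected and has at least as many edges as vertices; we reuse $n$ and $m$ for its size. It has a feasible flow $f^\circ$ with $\frac12\le f^\circ_e\le u_e-\frac12$ for all $e$. To obtain one, fill every edge halfway and correct the imbalances on the new edges.

Second, make the optimum unique, as in~\cite{KS,DS}. Choose each $r_e$ uniformly from $\{1,\dots,r\}$, where $r=n^{c}\sum_eu_e$, and replace $c_e$ by $(1+r\sum_{e'}u_{e'})c_e+r_e$. An integral flow that is optimal for the new costs is optimal for the old ones. With all other costs fixed, the optimal value is a concave piecewise linear function of $c_e$ with integer slopes in $[0,u_e]$. Two optimal flows can differ on $e$ only at one of its at most $u_e$ breakpoints. So with probability $1-n^{-c}$ there is a unique optimal flow $f^*$, which is integral.

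Call $e$ \emph{free} if $0<f_e^*<u_e$. By uniqueness, the free edges form a forest. For potentials $x$, write $t_e=x(e)-c_e$ and define
\[
\err(x)=\sum_e\big(u_e\max(t_e,0)-f^*_et_e\big).
\]
Every term of this sum is nonnegative. Every feasible flow $f$ satisfies $\sum_ef_et_e=\ip bx-\ip cf$. Applying this to $f^*$ and $f^\circ$ gives
\begin{equation}\label{eq:coercive}
\err(x)\ge\tfrac12\sum_e|t_e|-n^{O(1)} .
\end{equation}

\begin{lemma}\label{lem:strict}
There is a vector $z$ with $\err(z)=0$ and $|z(e)-c_e|\ge1/n$ for every edge that is not free.
\end{lemma}

\begin{proof}
By uniqueness and integrality, every simple cycle in the residual graph of $f^*$ costs at least $1$, unless it consists of the two copies of a free edge. So no negative cycle appears when we subtract $1/n$ from the cost of each residual edge that comes from a non-free edge. Shortest path potentials $z$ for these costs satisfy $z(e)\le c_e-1/n$ if $f_e^*=0$, $z(e)\ge c_e+1/n$ if $f^*_e=u_e$, and $z(e)=c_e$ otherwise.
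\end{proof}

For $n^{-O(1)}\le\mu\le n^{O(1)}$, let
\[
F_\mu(x)=\frac{\err(x)}{\mu}-\sum_e\ln\Big(1+\frac{u_e|t_e|}{2\mu}\Big).
\]
Since $\max(t,0)=(t+|t|)/2$, this is a smoothed objective with $a_e=2\mu/u_e$. Only its additive constant depends on $f^*$. Use the inequality $\ln(1+s)\le\ln A+s/A$, for a large enough $A=n^{O(1)}$, together with~\eqref{eq:coercive}. This gives
\begin{equation}\label{eq:sandwich}
\frac{\err(x)}{2\mu}-O(m\log n)\le F_\mu(x)\le\frac{\err(x)}{\mu},\qquad\text{and so}\qquad -O(m\log n)\le F_\mu^*\le0 .
\end{equation}

\subsection{An Exact Flow Algorithm}

\begin{theorem}\label{thm:main}
Let $G$ be a directed graph with $n$ vertices and $m$ edges, and with integer capacities, costs and demands of absolute value $n^{O(1)}$. With high probability, a minimum-cost flow can be computed, or infeasibility detected, in time
\[
\Ot(m)+n\,2^{O(\sqrt{\log n\log\log n})} .
\]
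The same bound holds for maximum $s$-$t$ flow in directed and undirected graphs.
\end{theorem}

\begin{proof}
Start from $x=0$ and a value $\mu=n^{O(1)}$ that is at least $\max(1,\err(0))$. By~\eqref{eq:sandwich}, $F_\mu(x)-F_\mu^*=O(\Gamma)$. A constant number of calls to Theorem~\ref{thm:solver} lowers this to at most $\Gamma$, and then $\err(x)=O(\mu\Gamma)$. After we halve $\mu$, \eqref{eq:sandwich} again gives $F_\mu(x)-F^*_\mu=O(\Gamma)$. We repeat this until we have finished a phase with $m^{-8}/2<\mu\le m^{-8}$.

By~\eqref{eq:coercive} and~\eqref{eq:sandwich}, one value $M=n^{O(1)}$ works for all calls and also bounds $|z(e)|$ for the vector $z$ of Lemma~\ref{lem:strict}. There are $O(\log n)$ calls, so the total time is $\Ot(\Gamma)$.

It remains to recover $f^*$ from the final $x$. Note that $\Gamma\le m^2$. We have $F_\mu(z)-F^*_\mu=O(m\log n)$, so Theorem~\ref{thm:solver} and~\eqref{eq:breg} give $D_{F_\mu}(z,x)=O(\Gamma)$. By Fact~\ref{fact:psi}(c,d), $|z(e)-x(e)|=O(\Gamma)\,\sigma_e(x)$ for every $e$. If $e$ is not free, then
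\[
1/n\le|z(e)-c_e|\le|z(e)-x(e)|+\sigma_e(x)=O(\Gamma)\,(2\mu+|t_e|),
\]
and hence $|t_e|=\Omega(m^{-3})>\sqrt\mu$. On the other hand, each term of $\err(x)$ is $O(\mu\Gamma)<\sqrt\mu$. The term of $e$ is at least $|t_e|$ unless $t_e>0$ and $f_e^*=u_e$, or $t_e<0$ and $f^*_e=0$.

Therefore $f_e^*=u_e$ if $t_e>\sqrt\mu$, $f^*_e=0$ if $t_e<-\sqrt\mu$, and $e$ is free otherwise. The free edges form a forest, so conservation determines their flows in linear time.

For maximum flow, add an edge from $t$ to $s$ with cost $-1$ and large capacity, and set all other costs and all demands to zero. An undirected edge is replaced by two opposite edges.
\end{proof}

By rounding, the same bound gives a $(1-\varepsilon)$-approximate maximum flow for real capacities with polynomially bounded ratio, for any $\varepsilon\ge n^{-O(1)}$.

\section{Removing Edges by Proximal Steps}\label{sec:outer}

In this section we prove Theorem~\ref{thm:solver}, assuming a solver for the bottom of the recursion. That solver is constructed in Section~\ref{sec:inner}.

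Let $J\le\log n$ be the depth of the recursion, to be chosen at the end. Put
\[
\kappa_0=\frac{576}{\phi^2},\qquad\beta=\frac1{8\log n},\qquad\delta=\frac{\beta}{160\kappa_0},\qquad\nu_j=\frac12+4\beta(J-j)\le1 .
\]
Then $1/\delta=\Ot(1)$, $72\delta^2\le1$ and $24\delta J\le1$. We will also choose thresholds $\Gamma_0\ge\Gamma_1\ge\dots\ge\Gamma_J=n$ with $\Gamma_0\ge m$.

\subsection{Instances}

The recursion adds new vertices, called \emph{centers}, and new edges, called \emph{spokes}. We call the edges of $E$ \emph{base edges}.

\begin{definition}\label{def:inst}
An \emph{instance of depth $j\le J$} consists of a starting point $x^0$ and a function that equals, up to an additive constant,
\[
F(x)=\ip qx+\sum_{e\in E}\varphi_e(x(e))+\sum_{\text{spokes }s}\omega_s\,\psi\big(\xi_s(x)/\ell_s\big),\qquad q\perp\one .
\]
Its \emph{gap} is $\gamma=F(x^0)-F^*$, and its \emph{size} is $\Sigma=\gamma+\Gamma_j$. We require the following.
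\begin{itemize}
\item \textbf{Base edges:} The function $\varphi_e$ is continuously differentiable. It has $\varphi_e''(t)=(a_e+|t-c_e|)^{-2}$, except on at most $j$ \emph{flat intervals}, where $\varphi_e''=0$. Each flat interval has the form $[t_0-2\ell,t_0+2\ell]$ with $\ell\le\delta(a_e+|t_0-c_e|)$.
\item \textbf{Spokes:} There are $O(jn\log^2n)$ spokes, each from a center to a vertex of $V$, and every center has one. Spoke $s$ has a length $\ell_s\in[\delta/2M,3\delta M]$, a list of $k_s\ge1$ base edges, and weight $\omega_s=72\delta^2k_s$. Its displacement $\xi_s(x)$ is $x(s)$ minus a constant, and its scale is $\sigma_s(x)=\ell_s+|\xi_s(x)|$.
\item \textbf{Guards:} If $j\ge1$, every base edge $e$ has two \emph{guards}. These are spokes from one center to the endpoints of $e$, and $e$ is on their lists. Whenever both guards have $|\xi_s(x)|\le\ell_s$, the derivative $\varphi_e'(x(e))$ equals a stored constant $\bar f_e$. Some spokes, including all guards, are marked \emph{live}. Every live spoke has $|\xi_s(x^0)|\le\frac{j-1}{2J}\ell_s$.
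\item \textbf{Bounds:} We have $\gamma\le M$, and every $x$ with $F(x)\le F(x^0)$ lies in
\[
\cB=\{x:\ |x(e)|\le M\text{ for all base edges},\ |\xi_s(x)|\le M^3\text{ for all spokes}\}.
\]
\end{itemize}
A \emph{solution} is a point $x$ with $F(x)\le F(x^0)$ and
\[
\gain_F(x,z)\le\nu_j\big(F(z)-F^*\big)+\Sigma/4\qquad\text{for all }z\in\cB .
\]
\end{definition}

The input of Theorem~\ref{thm:solver} is an instance of depth $0$. For $j\ge1$, we store the sum of $q$ and the contributions of all the constants $\bar f_e$ to the gradient. To evaluate $\nabla F(x)$, we then need to look only at the spokes and at the base edges that have a guard with $|\xi_s(x)|>\ell_s$.

All derivatives of edge and spoke terms vary over a range of length $n^{O(1)}$, and $\nabla F$ vanishes at a minimizer. Hence
\begin{equation}\label{eq:poly}
|\ip{\nabla F(x)}{z-z'}|\le n^{O(1)}\qquad\text{for all }x\text{ and all }z,z'\in\cB .
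\end{equation}
We write $D_e(z,x)$ and $D_s(z,x)$ for the nonnegative contributions of a base edge and a spoke to $D_F(z,x)$.

\begin{lemma}[Linear growth]\label{lem:growth}
For all $x$ and $z$, with $h=z-x$,
\[
\frac{|h(e)|}{\sigma_e(x)}\le8D_e(z,x)+1\qquad\text{and}\qquad\omega_s\,\psi\Big(\frac{h(s)}{\sigma_s(x)}\Big)\le D_s(z,x).
\]
\end{lemma}

\begin{proof}
The second inequality is Fact~\ref{fact:psi}(d). For the first, let $t=x(e)$ and $\sigma=\sigma_e(x)$, and assume by symmetry that $h(e)>0$. On $[t,t+\sigma]$ the scale is at most $2\sigma$. If a flat interval meets this range, the scale $\sigma_0$ at its midpoint satisfies $\sigma_0\le2\sigma+2\delta\sigma_0$. So $\sigma_0\le3\sigma$, and the interval has length at most $12\delta\sigma$. The flat intervals therefore cover at most half of $[t,t+\sigma]$, and $\varphi_e'(t+\sigma)-\varphi_e'(t)\ge1/(8\sigma)$. Integrating gives $D_e\ge(h(e)-\sigma)/(8\sigma)$.
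\end{proof}

\begin{lemma}[Few spokes move]\label{lem:few}
Let $F(x)\le F(x^0)$ and $0\le t_1<t_2\le1$. The spokes with $|\xi_s(x^0)|\le t_1\ell_s$ and $|\xi_s(x)|\ge t_2\ell_s$ satisfy $\sum_s k_s\le\gamma/(\delta(t_2-t_1))^2$.
\end{lemma}

\begin{proof}
For a convex function $\varphi$ on $[a,b]$,
\[
\frac{\varphi(a)+\varphi(b)}2-\varphi\Big(\frac{a+b}2\Big)=\frac12\int_a^b\min(t-a,b-t)\,\varphi''(t)\,dt .
\]
For each spoke in question, the interval between $\xi_s(x^0)$ and $\xi_s(x)$ contains a subinterval of length $(t_2-t_1)\ell_s$ on which the second derivative is at least $\omega_s/(4\ell_s^2)$. So the spoke contributes at least $\omega_s(t_2-t_1)^2/32$ to $\frac12(F(x^0)+F(x))-F(\frac12(x^0+x))$. This quantity is at most $\gamma$, and all other contributions to it are nonnegative.
\end{proof}

Section~\ref{sec:inner} proves the base case.

\begin{theorem}[Base case]\label{thm:base}
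There is $\kappa=\chi^{O(1)}$ such that, for every $1\le J\le\log n$, an instance of depth $J$ and size $\Sigma$ can be solved with high probability in time $\kappa\Sigma$.
\end{theorem}

\subsection{A Proximal Step}

Fix an instance $F$ of depth $j<J$. For $0\le\tau\le1$, let
\[
F_\tau(x)=F(x)-\tau\ip{\nabla F(x^0)}{x-x^0}.
\]
Call $x$ \emph{admissible} for $\tau<1$ if $F_\tau(x)\le F(x^0)$. We have $F_\tau=(1-\tau)F+\tau F_1$ and $F_1\ge F(x^0)$. So an admissible point satisfies $F(x)\le F(x^0)$, lies in $\cB$, and is admissible for every smaller $\tau$. It also satisfies $F_\tau(x)-F_\tau^*\le\gamma$. The minimizers of $F_\tau$ are admissible, and~\eqref{eq:poly} holds for $F_\tau$.

Given $\tau<1$ and an admissible $x$, we build a \emph{child} instance as follows.

\begin{enumerate}
\item Call a live spoke \emph{alarmed} if $|\xi_s(x)|>\frac j{2J}\ell_s$. Let $A$ be the set of base edges with an alarmed guard. If $j=0$, let $A=E$. Alarmed spokes are not live in the child.
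\item For $e\in A$, let $\ell_e$ be the power of two in $(\delta\sigma_e(x)/2,\ \delta\sigma_e(x)]$. Group the edges of $A$ by $\ell_e$.
\item Split each group into edge-disjoint $\phi$-expanders. To do so, apply Theorem~\ref{thm:exp} repeatedly to the leftover edges while more than $n$ remain. Then treat each remaining edge as an expander by itself.
\item For each expander, add a center and a live spoke to each vertex of the expander that has an edge in it. The spoke has the length of the group, and its list holds the edges of the expander at that vertex. These spokes become the guards of the expander's edges. Extend $x$ to a point $y^0$, and choose the constants so that every new spoke has $\xi_s(y^0)=0$.
\item For $e\in A$, let $H_e$ satisfy $H_e(0)=H_e'(0)=0$ and $H_e''(t)=\varphi''_e(x(e)+t)$ for $|t|\le2\ell_e$, with $H_e''=0$ elsewhere. Subtracting $H_e$ gives $e$ a new flat interval. Set $\bar f_e=\varphi_e'(x(e))$.
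\end{enumerate}
For a displacement $p$, put
\[
H(p)=\sum_{e\in A}H_e(p(e)),\qquad R(p)=\sum_{\text{new }s}\omega_s\psi(p(s)/\ell_s).
\]
The child has starting point $y^0$ and function
\[
F'(y)=F_\tau(y)-H(y-y^0)+R(y-y^0),
\]
where $F_\tau$ ignores the new centers. A \emph{proximal step} solves the child and replaces $x$ by the old coordinates of the solution.

By Lemma~\ref{lem:few}, the lists of the alarmed spokes have total length at most $(2J/\delta)^2\gamma$. So in all cases
\begin{equation}\label{eq:A}
|A|\le(2J/\delta)^2\,\Sigma .
\end{equation}
We build the child by modifying the parent in place and undo the changes afterwards. Apart from the recursive call, a step takes time $\Ot(\Sigma)$.

\begin{lemma}[Star bounds]\label{lem:stars}
For all $p$ we have $0\le H(p)\le R(p)/2$. Every vector $h$ on the old coordinates has an extension $\hat h$ such that each new center takes one of the values of $h$ on $V$, and for all $\theta>0$,
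\[
R(\theta\hat h)\le\kappa_0\,\delta^2\sum_{e\in A}\psi\big(\theta h(e)/\ell_e\big).
\]
\end{lemma}

\begin{proof}
On the new flat interval of $e$, the scale is at least $(1-2\delta)\ell_e/\delta$, so $H_e''\le2\delta^2/\ell_e^2$. On the same interval, the second derivative of $\psi(t/\ell_e)$ is at least $1/(9\ell_e^2)$. Thus $H_e(t)\le18\delta^2\psi(t/\ell_e)$ for all $t$. The value $p(e)$ is the difference of $p(s)$ and $p(s')$ for the two new guards $s,s'$. By Fact~\ref{fact:psi}(a),
\[
H_e(p(e))\le36\delta^2\big(\psi(p(s)/\ell_e)+\psi(p(s')/\ell_e)\big).
\]
Summing over $A$ proves the first claim. For the second, give each center a degree-weighted median of $h$ on its expander, and apply Lemma~\ref{lem:poincare}.
\end{proof}

The child is an instance of depth $j+1$. There are $O(\log n)$ groups and $O(\log n)$ rounds of decomposition per group, so it has $O(n\log^2n)$ new spokes. The conditions on base edges and guards hold by construction. If $F'(y)\le F'(y^0)$, then $F_\tau(y)+R(y-y^0)/2\le F_\tau(x)$. So the old coordinates of $y$ are admissible, the child's gap is at most $\gamma$, and $R(y-y^0)\le2M$. By Fact~\ref{fact:psi}(c), each new spoke then has $|\xi_s(y)|\le\ell_s(4M/\omega_s+1)\le M^3$.

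\begin{lemma}[One step]\label{lem:step}
Suppose that a proximal step moves from $x$ to $x'$, and let $\Delta=F_\tau(x)-F_\tau(x')$. Then $\Delta\ge0$, and the child has size $\Sigma'\le\frac43(\Delta+\Gamma_{j+1})$. For all $z\in\cB$ and $0<\theta\le1$,
\[
\gain_{F_\tau}(x',z)\le(\nu_{j+1}+\beta)\big(F_\tau(z)-F_\tau^*\big)+\beta\,\gain_{F_\tau}(x,z)+\frac{42(\Delta+\Gamma_{j+1})}\theta+40\kappa_0\theta|A| .
\]
\end{lemma}

\begin{proof}
Let $y$ be the child's solution, let $\gamma'$ be the child's gap, and put $p=y-y^0$. From
\[
F_\tau(x')+R(p)/2\le F'(y)\le F'(y^0)=F_\tau(x)
\]
we get $0\le R(p)\le2\Delta$ and $F'(y^0)-F'(y)\le\Delta$. Since $y$ is a solution, $F'(y)-F'^*\le\Sigma'/4$. So $\gamma'\le\Delta+\Sigma'/4$, which gives the bound on $\Sigma'$.

Let $h=z-x$, let $\hat h$ be the extension from Lemma~\ref{lem:stars}, and put
\[
v=\theta(\hat h-p),\qquad Y=F_\tau(z)-F^*_\tau,\qquad\mathcal E=8R(p)+2R(\theta\hat h).
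\]
The new spokes have $|\hat h(s)|\le2nM$, so $y^0+\hat h$ lies in the child's set $\cB$. By convexity, so does $y+v$. By Fact~\ref{fact:psi}(a), both $R(p+v)$ and $R(p-v)$ are at most $\mathcal E$. As $R$ and $H$ are convex and nonnegative,
\begin{align*}
\theta\,\gain_{F_\tau}(x',z)&=\gain_{F'}(y,y+v)+\ip{\nabla R(p)}{v}+\ip{\nabla H(p)}{-v}\\
&\le\gain_{F'}(y,y+v)+R(p+v)+H(p-v)\\
&\le\gain_{F'}(y,y+v)+\tfrac32\mathcal E .
\end{align*}
The old coordinates of $y+v$ are $(1-\theta)x'+\theta z$. Hence
\[
F'(y+v)\le F_\tau(x')+\theta Y+\mathcal E\le F'^*+\gamma'+\theta Y+\mathcal E .
\]
Since $y$ is a solution and $\nu_{j+1}\le1$, we conclude that
\begin{equation}\label{eq:step}
\theta\,\gain_{F_\tau}(x',z)\le\nu_{j+1}\theta Y+\tfrac54\Sigma'+\tfrac52\mathcal E .
\end{equation}

It remains to bound $R(\theta\hat h)$. For $e\in A$, let $r_e=|h(e)|/\sigma_e(x)$, so that $|h(e)|/\ell_e\le2r_e/\delta$. If $r_e\le2$, then $\psi(t)\le t^2/2$ gives $\delta^2\psi(\theta h(e)/\ell_e)\le8\theta^2$. If $r_e>2$, then Lemma~\ref{lem:growth} gives $r_e\le16D_e(z,x)$, and $\psi(t)\le|t|$ gives $\delta^2\psi(\theta h(e)/\ell_e)\le32\delta\theta D_e(z,x)$. Therefore
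\[
\tfrac52\mathcal E\le40\Delta+40\kappa_0\theta^2|A|+\beta\theta\,D_{F_\tau}(z,x).
\]
Substitute this into~\eqref{eq:step}, and use $D_{F_\tau}(z,x)\le Y+\gain_{F_\tau}(x,z)$.
\end{proof}

A \emph{block} is a sequence of $L=\Theta(\log n)$ consecutive proximal steps with the same $\tau$. We take $L$ large enough that $4^{-L}$ times the bound in~\eqref{eq:poly} is at most $1/4$.

\begin{lemma}[One block]\label{lem:block}
There is $\Lambda=\Ot(1)$, with $\Lambda\ge1$, for which the following holds. If a block lowers $F_\tau$ by $\Delta$ and ends at $x$, then for all $z\in\cB$,
\[
\gain_{F_\tau}(x,z)\le\nu_j\big(F_\tau(z)-F_\tau^*\big)+\Lambda\sqrt{(\Delta+\Gamma_{j+1})\Sigma}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:step} to each step with $\theta=\sqrt{(\Delta+\Gamma_{j+1})/\Sigma}\le1$, and use~\eqref{eq:A}. When the recurrence is unrolled, the initial gain is multiplied by $\beta^L$ and contributes at most $1$. The coefficient of $F_\tau(z)-F_\tau^*$ is at most $(\nu_{j+1}+\beta)/(1-\beta)\le\nu_{j+1}+4\beta=\nu_j$.
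\end{proof}

\subsection{A Recursive Approach by Homotopy}

Let $N=\lceil\log n\rceil$. Choose $S=\Theta(N\log n)$ so that $(1-1/N)^{S-1}$ times the bound in~\eqref{eq:poly} is at most $1$. Choose $P=\Ot(1)$ so that
\[
\zeta=\Lambda\sqrt{2/P}\le\min\Big(\frac1{NS},\frac1{32\Lambda^2}\Big).
\]
Let $\Pi=S(P+1)L=\Ot(1)$. None of these parameters depends on $J$. Finally, set
\[
\Gamma_j=n(N\Pi)^{J-j}\quad(1\le j\le J),\qquad\Gamma_0=m\log n+n(N\Pi)^J .
\]

\begin{center}
\begin{tabular}{|l|}
\hline
\textbf{Solve}\\
\hline\hline
Input: an instance $F$ of depth $j$ with starting point $x^0$.\\
\hline
1. If $j=J$, use Theorem~\ref{thm:base} and stop. Otherwise, let $x=x^0$.\\
\hline
2. Let $\tau_k=(1-1/N)^k$ for $0\le k<S$, and let $\tau_S=0$.\\
\hline
3. For $k=1,\dots,S$, run $P+1$ blocks on $F_{\tau_k}$, solving the children recursively.\\
\hline
4. Output $x$.\\
\hline
\end{tabular}
\end{center}

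\begin{lemma}[Shrinking]\label{lem:shrink}
Let $j<J$. If every recursive call returns a solution, then so does \textbf{Solve}. The sizes of the children add up to at most $4\Sigma/N$.
\end{lemma}

\begin{proof}
All iterates are admissible. Consider stage $k$. It lowers $F_{\tau_k}$ by at most $\gamma$, so one of its first $P$ blocks lowers $F_{\tau_k}$ by at most $\Sigma/P$. Also $\Gamma_{j+1}\le\Sigma/P$. Apply Lemma~\ref{lem:block} to that block, with $z$ a minimizer. From the end of that block until the end of the stage,
\begin{equation}\label{eq:track}
F_{\tau_k}(x)-F_{\tau_k}^*\le\zeta\Sigma .
\end{equation}
In particular, the last block of stage $S$ lowers $F_{\tau_S}=F$ by at most $\zeta\Sigma$. We have $\Lambda\sqrt{\zeta+1/P}\le\Lambda\sqrt{2\zeta}\le1/4$, so Lemma~\ref{lem:block} shows that the output is a solution.

Let $x_k$ be the point at the end of stage $k$, with $x_0=x^0$, and let $\Delta_k=F_{\tau_k}(x_{k-1})-F_{\tau_k}(x_k)$. Inequality~\eqref{eq:track} also holds for $k=0$, because $x^0$ minimizes $F_1$. For $1\le k<S$ we have
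\[
F_{\tau_k}=\Big(1-\frac1N\Big)F_{\tau_{k-1}}+\frac1NF,\qquad\text{and so}\qquad\Delta_k\le\zeta\Sigma+\frac{F(x_{k-1})-F(x_k)}N .
\]
By~\eqref{eq:track} and the choice of $S$, $\Delta_S\le\zeta\Sigma+1$. The differences of $F$ telescope, and hence
\[
\sum_k\Delta_k\le S\zeta\Sigma+\frac\gamma N+1\le\frac{2\Sigma}N .
\]
There are $\Pi$ children, and $\Pi\,\Gamma_{j+1}\le\Sigma/N$. By Lemma~\ref{lem:step}, their total size is at most $\frac43\cdot3\Sigma/N$.
\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
Let $J$ be the least positive integer with $(N/4)^J\ge\kappa$. Then $J=O(\sqrt{\log n/\log\log n})$, so $\Gamma=\Gamma_0=m\log n+n\chi^{O(1)}$. Run \textbf{Solve} on the input, which has size $\Sigma_0=\gamma+\Gamma$. There are $\chi^{O(1)}$ calls, so with high probability all randomized subroutines succeed.

By Lemma~\ref{lem:shrink}, the instances of depth $j$ have total size at most $(4/N)^j\Sigma_0$. A call of size $\Sigma$ and depth less than $J$ takes time $\Ot(\Sigma)$ outside its children, so these calls take time $\Ot(\Sigma_0)$ in all. The calls of depth $J$ take time at most $\kappa(4/N)^J\Sigma_0\le\Sigma_0$. Since $\nu_0\le1$, the output has the stated property.
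\end{proof}

\section{Cut Descent on a Stack of Trees}\label{sec:inner}

In this section we prove Theorem~\ref{thm:base}. Fix an instance of depth $J$. Its size is $\Sigma=\gamma+n$, it has $\Ot(n)$ coordinates and spokes, and every live spoke has $|\xi_s(x^0)|\le\ell_s/2$. Here ``edge'' means a base edge or a spoke. We use a parameter $\eta\le1/100$, which is fixed in Section~\ref{sec:descent}.

\subsection{Stored Derivatives and Weights}

Each edge stores a value of its derivative and a weight $w_e\ge0$. Each spoke is either \emph{hot} or \emph{cold}. We change these data only when we \emph{refresh} an edge, as follows.

\begin{itemize}
\item \textbf{Spoke:} A live spoke becomes hot if $|\xi_s(x)|\ge0.9\ell_s$ and cold if $|\xi_s(x)|\le0.7\ell_s$; otherwise it keeps its state. Spokes that are not live stay cold. We store the current derivative. We set $w_s=k_s/\sigma_s(x)$ if $s$ is hot and $w_s=\sqrt{k_s}/\sigma_s(x)$ if it is cold. If the state has changed, we refresh every base edge on the list of $s$.
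\item \textbf{Base edge:} If $e$ has a hot guard, we store its current derivative and set $w_e=1/\sigma_e(x)$. Otherwise we store $\bar f_e$ and set $w_e=0$.
\end{itemize}
Initially all spokes are cold and all base edges have weight zero, so initialization takes time $\Ot(n)$. The edges of positive weight always form a connected graph, since the endpoints of each base edge are joined through its guards.

Let $\tilde g$ be the gradient computed from the stored derivatives. We call the data \emph{accurate} if, for every edge with $w_e>0$, the value $x(e)$ has travelled a total distance of at most $\eta/(8w_e)$ since the last refresh of $e$.

\begin{lemma}\label{lem:data}
Suppose that the data are accurate. Then
\begin{equation}\label{eq:graderr}
|\ip{\nabla F(x)-\tilde g}{h}|\le\tfrac\eta2\norm h_w\qquad\text{for all }h .
\end{equation}
If also $F(x)\le F(x^0)$, then the hot spokes have $\sum_s k_s\le100\gamma/\delta^2$, and there is $W=\Ot(1)$, with $W\ge2$, such that
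\begin{equation}\label{eq:width}
\norm{z-x}_w\le W\big(D_F(z,x)+\Sigma\big)\qquad\text{for all }z .
\end{equation}
\end{lemma}

\begin{proof}
Let $e$ have positive weight, and let $\sigma$ be its scale at its last refresh. Since $1/w_e\le\sigma$, the edge has moved by at most $\eta\sigma/8$. So its scale has stayed within a factor $2$ of $\sigma$. Its second derivative has stayed below $4w_e^2$; for spokes this uses $\omega_s\le k_s$. Its derivative has therefore changed by at most $\eta w_e/2$.

The same bound on movement shows that cold live spokes have $|\xi_s|\le\ell_s$ and that hot spokes have $|\xi_s|\ge0.6\ell_s$. By the first of these facts, the stored derivative of an edge of weight zero is exact, which proves~\eqref{eq:graderr}. By the second, Lemma~\ref{lem:few} gives the bound on hot spokes.

For~\eqref{eq:width}, let $r$ be the change of an edge between $x$ and $z$, in absolute value, divided by its current scale. Up to a factor $2$, a base edge of positive weight contributes $r$ to $\norm{z-x}_w$, a cold spoke contributes $\sqrt{k_s}\,r$, and a hot spoke contributes $k_sr$. By Lemma~\ref{lem:growth} and Fact~\ref{fact:psi}(c), these are at most
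\[
8D_e+1,\qquad D_s/\delta^2+1,\qquad D_s/\delta^2+k_s,
\]
respectively. Every base edge of positive weight is on the list of a hot spoke. So the additive terms sum to $\Ot(n+\gamma)$.
\end{proof}

\subsection{Patching Trees}

A \emph{covering tree} is a rooted tree whose leaves include the coordinates, in which each non-root node $a$ carries a measure $\pi_a$ on the edges. We require that $\pi_a$ has total mass $\capa(a)$ and that $\pi_a(e)\ge w_e$ for every $e\in\partial C_a$. In particular, $w(\partial C_a)\le\capa(a)$.

We keep a stack of trees $\cT_0,\cT_1,\dots,\cT_d$, where $d=O(\sqrt{\log n/\log\log n})$. Let $x^{(i)}$ and $w^{(i)}$ be the point and the weights at the time when $\cT_i$ was built. Lemma~\ref{lem:static} in the appendix turns Theorem~\ref{thm:approx} into a procedure that builds a tree of depth $\Ot(1)$ and quality $\alpha=\Ot(1)$ with high probability.

To build $\cT_0$, apply that procedure to the edges of positive weight, and let $\pi_a$ be the restriction of $w$ to $\partial C_a$. For $i\ge1$, we \emph{patch} $\cT_{i-1}$ as follows.

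\begin{enumerate}
\item Let $X$ be the set of edges that have positive weight and have been refreshed since $\cT_{i-1}$ was built. If $X$ is empty, let $\cT_i=\cT_{i-1}$.
\item Otherwise, let $Z$ be the set of nodes on the paths from the endpoints of $X$ to the root. Form a graph $G'$ on $Z$ from the tree edges inside $Z$ and the edges of $X$. A tree edge keeps its capacity and its measure. An edge $e\in X$ gets capacity $w_e$ and the point mass $w_e$ at $e$.
\item Apply Lemma~\ref{lem:static} to $G'$, obtaining a tree $T$ with leaf set $Z$. Each non-root node of $T$ receives the sum of the measures of the edges of $G'$ that leave its cluster.
\item Form $\cT_i$ from $T$ by letting each node of $Z$ keep its old children outside $Z$, together with their subtrees.
\end{enumerate}

Each patch increases the depth by $\Ot(1)$, so all the trees have depth $\Ot(1)$ and $G'$ has $\Ot(|X|)$ edges. After the weights of $X$ are added, each patch multiplies the total capacity by at most $\Ot(1)$. So all capacities lie between $n^{-O(1)}$ and $n^{O(1)}$ while $x\in\cB$.

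\begin{lemma}\label{lem:patch}
The tree $\cT_i$ is a covering tree for $w^{(i)}$, and for all $h$,
\[
\norm h_{\cT_i}\le2\alpha^{i+1}\max_{i'\le i}\norm h_{w^{(i')}} .
\]
\end{lemma}

\begin{proof}
We use induction on $i$; the case $i=0$ is immediate. An edge outside $X$ either has its old weight or has weight zero. An old node outside $Z$ keeps its cluster and its measure, and no edge of $X$ leaves that cluster. So the covering condition holds there.

Now let $a$ be a node of $T$, and let $e\in\partial C_a$ have positive weight. If $e\in X$, then $e$ itself leaves the cluster of $a$ in $G'$. Otherwise, the nearest ancestors in $Z$ of the two endpoints of $e$ lie on opposite sides of that cluster. The path between these ancestors in $\cT_{i-1}$ lies in $Z$ and is part of the tree path of $e$. One of its edges leaves the cluster, and by induction the measure of that edge gives $e$ mass at least $w_e$.

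For the norm, take an optimal extension of $h$ to $\cT_{i-1}$. Its cost on $G'$ is at most its cost on the tree edges inside $Z$ plus $\norm h_{w^{(i)}}$. We can extend it from $Z$ to $T$ at $\alpha$ times that cost, and the cost outside $Z$ does not change. Thus
\[
\norm h_{\cT_i}\le\alpha\big(\norm h_{\cT_{i-1}}+\norm h_{w^{(i)}}\big).
\]
The claim follows by summing a geometric series, since $\alpha\ge2$.
\end{proof}

\begin{lemma}\label{lem:impl}
Building $\cT_0$ and later removing it takes time nearly linear in the number of edges of positive weight. For $i\ge1$, building and removing $\cT_i$ takes time $\Ot(1+|X|)$ once $X$ is known. Each of the following operations on the top tree takes time $\Ot(1)$:
\begin{itemize}
\item reading a coordinate of $x$, or changing a stored derivative;
\item adding a multiple of $\one_{C_a}$ to $x$;
\item finding a node with $|\tilde g(C_a)|>\eta\,\capa(a)$, if there is one;
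\item sampling an edge from $\pi_a/\capa(a)$.
\end{itemize}
\end{lemma}

\begin{proof}
We keep one tree and patch it in place, saving the old parents and measures of $Z$. Each node stores an offset, and $x_v$ is the sum of the offsets on the root path of $v$. Each node also stores $\tilde g(C_a)$, and we keep a list of the nodes that violate the inequality. Changing a derivative affects two root paths. This gives the first three operations.

When a patch is applied or removed, subtrees outside $Z$ keep their offsets and sums. For each node of $Z$, we compute the sum of the offsets on its root path, and the part of $\tilde g$ that lies at the node or in its subtrees outside $Z$. From these we recompute the offsets and sums in the part of the tree that changes. Only $\Ot(|X|)$ nodes are involved.

To represent $\pi_a$, we store the edges of $G'$ that leave the cluster, with prefix sums of their capacities. Each edge of $G'$ occurs in $\Ot(1)$ such lists. To sample, we choose an edge of $G'$ in proportion to its capacity. If it is a tree edge, we recurse on its saved measure, which belongs to an earlier tree.
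\end{proof}

\subsection{The Descent Algorithm}\label{sec:descent}

Let $K=\lceil\chi\rceil$, and choose $d=O(\sqrt{\log n/\log\log n})$ so that $K^d$ is at least the number of edges. Put
\[
\eta=\frac1{60W\alpha^{d+1}},\qquad\lambda=\frac{C\log n}\eta,
\]
where $C$ is a large constant. Both $1/\eta$ and $\lambda$ are $\chi^{O(1)}$. The algorithm calls \textbf{Descend}$(0)$ and outputs $x$.

\begin{center}
\begin{tabular}{|l|}
\hline
\textbf{Descend}$(i)$, for $0\le i\le d$\\
\hline\hline
1. Build $\cT_i$, call \textbf{Descend}$(i+1)$, and remove $\cT_i$.\\
\hline
2. If the last $L$ calls made by this invocation all stalled, return \emph{stall}.\\
\hline
3. If $i\ge1$ and $K^{d-i+1}$ or more refreshes have occurred in this invocation,\\
\quad return \emph{progress}. Otherwise, go to 1.\\
\hline\hline
\textbf{Descend}$(d+1)$\\
\hline\hline
1. Find a node $a$ of $\cT_d$ with $|\tilde g(C_a)|>\eta\,\capa(a)$. If there is none, return \emph{stall}.\\
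\hline
2. Let $t=1/(\lambda\,\capa(a))$, and replace $x$ by $x-t\,\mathrm{sign}(\tilde g(C_a))\,\one_{C_a}$.\\
\hline
3. Refresh an edge sampled from $\pi_a/\capa(a)$, and return \emph{progress}.\\
\hline
\end{tabular}
\end{center}

\begin{lemma}\label{lem:moves}
With high probability, the data remain accurate, $F$ never increases, and the total number of refreshes is $r\le\chi^{O(1)}\gamma$.
\end{lemma}

\begin{proof}
The tree $\cT_d$ is built just before each move, so it is a covering tree for the current weights.

We first count moves and refreshes for as long as the data remain accurate. By~\eqref{eq:graderr}, the derivative of $F$ along a move is at most $-\frac\eta2\capa(a)$. So each move lowers $F$ by at least $\eta/(2\lambda)$, and there are at most $2\lambda\gamma/\eta$ moves. Each move has $t\,w(\partial C_a)\le1/\lambda$. The total distance travelled by all edges, weighted by $w$, is therefore at most $2\gamma/\eta$.

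Before a spoke turns from hot to cold, $|\xi_s|$ must cross from $0.9\ell_s$ to $0.7\ell_s$ while $w_s\ge k_s/(4\ell_s)$. This uses weighted distance at least $k_s/20$. So these changes of state cause at most $40\gamma/\eta$ refreshes. Changes from cold to hot cause at most the same number plus $100\gamma/\delta^2$, by Lemma~\ref{lem:data}. This proves the bound on $r$.

Now consider accuracy. A move that shifts an edge $e$ of positive weight by $t$ samples it with probability at least $w_e/\capa(a)=\lambda w_et$, conditioned on the entire past. Starting from the beginning or from any refresh of $e$, the probability that $e$ goes unsampled while these numbers add up to $c\ln n$ is at most $n^{-c}$. One more move adds at most $1$ to the sum. Outside this event, $e$ travels at most $(c\ln n+1)/(\lambda w_e)\le\eta/(8w_e)$ before its next refresh. Only $n^{O(1)}$ refreshes occur before the first failure of accuracy, so a union bound completes the proof.
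\end{proof}

The next lemma shows why old weights never have to be removed from a tree.

\begin{lemma}\label{lem:stall}
Assume that the data remain accurate and that all the trees have the stated quality. When \textbf{Descend}$(0)$ returns, $x$ is a solution.
\end{lemma}

\begin{proof}
Fix $z\in\cB$, and put
\[
Y=\max\big(\Sigma,\ F(z)-F^*\big),\qquad\mathcal P=\{z'\in\cB:F(z')-F^*\le Y\},\qquad Q(x)=\max_{z'\in\mathcal P}\gain_F(x,z').
\]
The set $\mathcal P$ contains $z$ and every iterate. For $z'\in\mathcal P$ we have $D_F(z',x^{(i)})\le Y+Q(x^{(i)})$. So~\eqref{eq:width} and the triangle inequality give
\begin{equation}\label{eq:diam}
\norm{z'-z''}_{w^{(i)}}\le2W\big(2Y+Q(x^{(i)})\big)\qquad\text{for all }z',z''\in\mathcal P .
\end{equation}

Let $Q_i=\max\big(Y,Q(x^{(0)}),\dots,Q(x^{(i-1)})\big)$. This value is constant during a call to \textbf{Descend}$(i)$. We claim that if \textbf{Descend}$(i)$ stalls at a point $x$, then $Q(x)\le Q_i/4$.

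For $i=d+1$, the tree $\cT_d$ has no violating node, and the current weights are $w^{(d)}$. By~\eqref{eq:tree}, \eqref{eq:graderr}, Lemma~\ref{lem:patch} and~\eqref{eq:diam}, every $z'\in\mathcal P$ satisfies
\[
\gain_F(x,z')\le\eta\norm{x-z'}_{\cT_d}+\tfrac\eta2\norm{x-z'}_{w^{(d)}}\le\tfrac52\eta\,\alpha^{d+1}\cdot6WQ_{d+1}=Q_{d+1}/4 .
\]

For $i\le d$, let the last $L$ calls to \textbf{Descend}$(i+1)$ lead from $x_0$ through $x_1,\dots,x_L$. The call that ends at $x_{k+1}$ uses a tree $\cT_i$ built at $x_k$. By downward induction on $i$,
\[
Q(x_{k+1})\le\tfrac14\max\big(Q_i,Q(x_k)\big).
\]
Hence $Q(x_L)\le\max\big(Q_i/4,\ 4^{-L}Q(x_0)\big)$. The second term is at most $1/4\le Q_i/4$, by~\eqref{eq:poly} and the choice of $L$. This proves the claim.

The call \textbf{Descend}$(0)$ can return only by stalling. Therefore
\[
\gain_F(x,z)\le Y/4\le\tfrac14\big(F(z)-F^*\big)+\Sigma/4 .\qedhere
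\]
\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Lemmas~\ref{lem:moves} and~\ref{lem:stall} give correctness, so it remains to bound the time. Let $n_i$ be the number of calls to \textbf{Descend}$(i)$. Each of them makes at most $L$ calls for every child that reports progress, and at most $L$ further calls. A child that reports progress accounts for at least $K^{d-i}$ refreshes. Thus $n_0=1$ and $n_{i+1}\le L(n_i+r/K^{d-i})$. By induction,
\[
n_{i+1}\le(2L)^{i+1}\big(1+r/K^{d-i}\big).
\]

The tree $\cT_i$ is built $n_{i+1}$ times, and each build takes time $\Ot(\min(K^{d-i+1},\,n+r))$. For $i\ge1$, this holds because fewer than $K^{d-i+1}$ refreshes have occurred since $\cT_{i-1}$ was built. For $i=0$, it holds because at most $\min(K^d,\Ot(n)+r)$ edges have positive weight. The total time is therefore
\[
(2L)^{d+1}\,\Ot(n+Kr)\le\chi^{O(1)}(n+\gamma).
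\]
Only $n^{O(1)}$ trees are built, so all of them have quality $\alpha$ with high probability. Every parameter in this section can be chosen uniformly for $J\le\log n$.
\end{proof}

The subpolynomial factor originates in Lemma~\ref{lem:patch}. Each of the $d$ patches multiplies the quality by $\alpha$, and using fewer patches makes $K$ larger. We do not know how to avoid this loss, or how to extend the recursion of Section~\ref{sec:outer} so that it removes vertices as well as edges.

\appendix

\section{Some Facts about the Penalty and about Trees}

\subsection{The Penalty}

\begin{fact}\label{fact:psi}
For all real $t$ and $t'$, and all $k\ge1$:
\begin{enumerate}
\item[(a)] $\psi(kt)\le k^2\psi(t)$ and $\psi(t+t')\le2\psi(t)+2\psi(t')$.
\item[(b)] $\psi(t)\le\min(t^2/2,|t|)$.
\item[(c)] $\sqrt k\,|t|\le2k\psi(t)+1$.
\item[(d)] $D_\psi(t+t',t)\ge\psi\big(t'/(1+|t|)\big)$.
\end{enumerate}
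\end{fact}

\begin{proof}
For (a), integrate $\psi'(kt)\le k\psi'(t)$ over $t\ge0$, and then use convexity with $k=2$. Part (b) follows from $|\psi'(t)|\le\min(|t|,1)$. For (c), the inequality $\ln(1+|t|)\le(|t|+1)/2$ gives the case $k=1$; apply it to $\sqrt k\,t$ and use (a). For (d), integrate $\psi''(t+s)\ge(1+|t|+|s|)^{-2}$ twice.
\end{proof}

The next lemma is the proof of Cheeger's inequality, with $\psi$ in place of the square.

\begin{lemma}\label{lem:poincare}
In a $\phi$-expander with degrees $k_v$, where $\phi\le1$, let $c$ be a median of $h$ weighted by the degrees. Then
\[
\sum_vk_v\,\psi(h_v-c)\le\frac8{\phi^2}\sum_e\psi(h(e)).
\]
\end{lemma}

\begin{proof}
Assume that $c=0$, and call the left side $I$. The vector $g_v=\mathrm{sign}(h_v)\psi(h_v)$ has weighted median $0$. Integrating the expansion inequality over its level sets gives $\phi I\le\sum_e|g(e)|$.

Let $t$ be the larger of the two values $|h_v|$ at the endpoints of $e$. Then $|g(e)|\le|h(e)|\,\psi'(t)$. For $0<\epsilon\le1$, convexity and Fact~\ref{fact:psi}(a) give
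\[
|h(e)|\,\psi'(t)\le\epsilon\big(\psi(t+|h(e)|/\epsilon)-\psi(t)\big)\le\epsilon\,\psi(t)+\frac2\epsilon\,\psi(h(e)).
\]
Summing over the edges, $\phi I\le\epsilon I+\frac2\epsilon\sum_e\psi(h(e))$. Take $\epsilon=\phi/2$.
\end{proof}

\subsection{Trees}

We apply Theorem~\ref{thm:approx} to graphs that may be much smaller than $n$, so we need to amplify its success probability.

\begin{lemma}\label{lem:static}
There is $\alpha=\Ot(1)$, with $\alpha\ge2$, for which the following holds. Given a connected graph with $k\le n^{O(1)}$ edges and weights between $n^{-O(1)}$ and $n^{O(1)}$, we can build in time $\Ot(k)$ a tree $T$ of depth $\Ot(1)$ whose leaves are the vertices, with $\capa(a)=w(\partial C_a)$. With probability $1-n^{-c}$, it satisfies $\norm h_T\le\alpha\norm h_w$ for all $h$.
\end{lemma}

\begin{proof}
Scale the weights and round them to integers, changing each by a factor of at most $2$. Apply Theorem~\ref{thm:approx}, and add the singletons and the full vertex set to the family. This gives a tree $T$, whose capacities we compute from the true weights. By linear programming duality,
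\[
\norm h_T=\max\{\ip bh:\ b\perp\one,\ |b(C_a)|\le\capa(a)\text{ for all }a\}.
\]
So with probability at least $1/2$, the tree is \emph{good}: $\norm h_T\le\alpha_0\norm h_w$ for all $h$, where $\alpha_0=\Ot(1)$.

Build $O(\log n)$ such trees independently. With probability $1-n^{-c}$, one of them is good. Say that $T$ \emph{beats} $T'$ if $\norm{\one_C}_T\le\alpha_0\,w(\partial C)$ for every cluster $C$ of $T'$. A good tree beats every tree. If $T$ beats $T'$, then expanding $h$ in the cluster indicators of $T'$ gives $\norm h_T\le\alpha_0\norm h_{T'}$. So any tree that beats all the trees has quality $\alpha=\alpha_0^2$, and we output such a tree.

To test the condition, note that $\norm{\one_C}_T$ is the minimum cut in $T$ between $C$ and the other leaves. For each node, precompute the cost of separating it from all the leaves below it. Dynamic programming over the ancestors of $C$ then finds this minimum cut in time $\Ot(|C|)$. The clusters of each tree have total size $\Ot(k)$.
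\end{proof}

\end{document}
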